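\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\hq}{/\!\!/}

\begin{document}

\title[Symplectomorphism groups of toric 4-manifolds]{The homotopy type of symplectomorphism groups of toric 4-manifolds and of $n$-fold blow-ups of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the symplectomorphism groups of blow-ups of $\CP^2$, at any number of points, with moduli of complex structures. For every closed symplectic toric 4-manifold with $b_2\ge4$, the group of symplectomorphisms acting trivially on homology is shown to be weakly equivalent to the loop space of the moduli stack of marked complex surfaces on which the symplectic class is K\"ahler. This identifies its homotopy Lie algebra and shows that all its homotopy groups are finitely generated.

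The result follows from a theorem on forms with $c_1\cdot[\omega]>0$ satisfying two explicit inequalities. The proof uses adjoint classes to bound the $J$-holomorphic curves of nonpositive area, independently of the number of blow-ups. As a further application we treat $n$ equal blow-ups of capacity at most $2/9$ and total capacity less than $3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most of what is known about the homotopy type of symplectomorphism groups concerns rational surfaces with small second Betti number. Gromov \cite{Gro} treated $\CP^2$ and the monotone $S^2\times S^2$. Abreu and McDuff \cite{AM} treated all rational ruled surfaces, and Abreu, Granja and Kitchloo \cite{AGK} showed that for these the integrable complex structures account for the whole topology of the group. One blow-up of $S^2\times S^2$ was studied by Lalonde and Pinsonnault \cite{LP,Pin}, and two by Anjos and Pinsonnault \cite{AP}. Anjos and Eden \cite{AE} computed the rational homotopy Lie algebra for three generic blow-ups of the monotone $S^2\times S^2$. Evans \cite{Eva} dealt with the monotone blow-ups of $\CP^2$ at three, four and five points.

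Less is known for an arbitrary number $n$ of blow-ups. J.~Li, T.-J.~Li and Wu \cite{LLW} determined the group of components for most forms with $c_1\cdot[\omega]>0$. Anjos, K\k{e}dra and Pinsonnault \cite{AKP} found the homotopy type for $n$ equal blow-ups of $\CP^2$ of total capacity less than $1$.

The manifolds in \cite{LP,Pin,AP,AE} are, with few exceptions, toric, and the computations start from a list of all configurations of $J$-holomorphic curves. That list has 56 entries in \cite{AE} and grows without bound with $n$. Our goal is to describe the symplectomorphism groups of all toric 4-manifolds at once.

Let $X=\CP^2\#n\overline{\CP}{}^2$ with $n\ge3$, and identify $H^2(X)$ with $H_2(X)$. After a diffeomorphism, any symplectic form $\omega$ has canonical class $K=-3H+\sum E_i$ and \emph{reduced} class
$$u=\nu H-\sum\delta_iE_i,\qquad \delta_1\ge\dots\ge\delta_n>0,\quad \nu\ge\delta_1+\delta_2+\delta_3$$
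(see \cite[Section 2]{ALLP}). Put $\delta_i=0$ for $i>n$, and
$$F=H-E_1,\qquad f=u(F)=\nu-\delta_1,\qquad s=c_1\cdot u=3\nu-\sum\delta_i.$$
Let $G_\omega$ be the group of symplectomorphisms acting trivially on homology, and $\Diff_h$ the corresponding group of diffeomorphisms. Let $\A_u$ be the space of almost complex structures tamed by some form in the class $u$. The group $\Diff_h$ acts transitively on these forms, so $BG_\omega$ is weakly equivalent to the homotopy quotient $\A_u\hq\Diff_h$ \cite{McD,ALLP}. The subspace $\I_u$ of integrable structures consists of those for which $u$ is a K\"ahler class \cite{LZ1}. Thus
$$\M_u=\I_u\hq\Diff_h$$
is the homotopy type of the moduli stack of marked rational surfaces on which $u$ is K\"ahler, and there is a natural map $\M_u\to BG_\omega$.

\begin{theorem}\label{toric}
If $(X,\omega)$ is toric, then $\M_u\to BG_\omega$ is a weak homotopy equivalence. In particular, $\pi_*(G_\omega)\otimes\Q$ with the Samelson product is the homotopy Lie algebra of the moduli stack, and every homotopy group of $G_\omega$ is finitely generated.
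\end{theorem}

There is no restriction on the moment polygon. Its number of edges is arbitrary, and $s/f$, the ratio of its lattice perimeter to its lattice width, may be arbitrarily small. Theorem \ref{toric} is a consequence of our main theorem.

\begin{theorem}\label{main}
Suppose that
\begin{equation}\label{hyp}
s>0,\qquad \delta_2+\dots+\delta_9<2\nu+s,\qquad \delta_2+\dots+\delta_{11}<2\nu+\delta_1+s.
\end{equation}
Then $\M_u\to BG_\omega$ is an isomorphism on integral homology, which is finitely generated in each degree. Unless $\delta_2=\delta_3=\delta_4=\delta_5=f/2$, both spaces are simply connected and the map is a weak homotopy equivalence.
\end{theorem}

We follow \cite{AGK} in comparing a stratification of almost complex structures with its integrable part, and \cite{McD,ALLP} in varying the class $u$. The new point is a bound on the curves that matter. A sum $D$ of curves of nonpositive area makes the area of the adjoint class $K+D+2F$ smaller than $2f$. This leaves a short list of possibilities for the part of $D$ transverse to the ruling, whatever $n$ is. The corresponding strata are then simplified by blowing up and down, a method used for isotopy problems in \cite{GS}.

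\subsubsection*{Organization of the paper}
Section \ref{curves} classifies the curves of nonpositive area. Section \ref{homotopy} studies the spaces of configurations and ends with the proof of Theorem \ref{main}. Section \ref{appl} contains the applications, including Theorem \ref{toric}, and Section \ref{rest} describes the cases we do not cover. Appendix \ref{NM} proves a numerical criterion for taming. Appendix \ref{diff} treats the differential topology of the strata.

\section{The structure of $J$-holomorphic curves}\label{curves}

A \emph{curve} is an irreducible reduced $J$-holomorphic curve, and the \emph{area} of a class $A$ is $u(A)$, even when $u$ does not tame $J$. Put $\chi(A)=1+\frac12(A^2-K\cdot A)$. We use positivity of intersections, the adjunction formula, and the following consequence of Taubes' theorem \cite{LL}. For every tamed $J$, each exceptional class is represented by a positive sum of curves, and so is a multiple of each rational class in the forward cone.

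\subsection{Reduced classes}
Let $F'=H-E_2$ and $T_k=3H-E_1-\dots-E_{\min(k,n)}$. Since $u$ is reduced,
\begin{equation}\label{areas}
u(H),\,u(F'),\,u(T_7)\ge f,\qquad u(T_5)\ge2f,\qquad u(T_3)\ge3f,\qquad u(T_k)\ge u(T_{k+1})\ge s.
\end{equation}
The last two inequalities in \eqref{hyp} read
\begin{equation}\label{hyp2}
u(T_9)+s>f,\qquad u(H+T_{11})+s>2f.
\end{equation}
The simple roots $l_0=H-E_1-E_2-E_3$ and $l_i=E_i-E_{i+1}$ have nonnegative area. Reflecting $A$ in a simple root $l$ preserves $\chi(A)$, and does not increase the area if $A\cdot l<0$. A class $A=aH-\sum m_iE_i$ is reduced if $m_n\ge0$ and $A\cdot l_i\ge0$ for all $i$. It is then a nonnegative integral combination of $H,F,F+F',T_3,\dots,T_n$.

\begin{lemma}\label{moving}
Assume \eqref{hyp}. If $A\cdot F\ge0$ and $\chi(A)\ge2$, then $u(A)+s>f$.
\end{lemma}
\begin{proof}
We have $2\chi(A)=(a+1)(a+2)-\sum m_i(m_i+1)$ and $m_1\le a$, so $a\ge0$. Replace negative $m_i$ by $0$, sort the $m_i$, and reflect in $l_0$ if $m_1+m_2+m_3>a$. These steps neither increase the area nor decrease $\chi$. The last one lowers $a$. It keeps $a\ge0$, because $m_1+m_2+m_3\ge2a+1$ would give $\sum m_i(m_i+1)\ge(2a+1)(2a+4)/3>a(a+3)$. So we may assume that $A$ is reduced. If $n\ge9$, combinations of $T_9,\dots,T_n$ have $\chi\le1$. Hence $u(A)\ge\min(f,u(T_8))$, and \eqref{hyp2} applies.
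\end{proof}

The next lemma is a variant of known statements; compare \cite{Z1}.

\begin{lemma}\label{nef}
If $s>0$ and $J\in\A_u$, then $F\cdot C\ge0$ for every curve $C$.
\end{lemma}
\begin{proof}
Suppose that $C=aH-\sum m_iE_i$ with $m_1>a$. Adjunction gives $\sum m_i(m_i-1)\le(a-1)(a-2)$, so $\alpha=-a\ge0$. Put $x_i=\max(-m_i,0)$ and $A=\alpha H-\sum x_iE_i$. Then
$$\textstyle\sum x_i(x_i+1)\le(\alpha+1)(\alpha+2),\qquad u(C)\le-u(A)-\max(m_1,0)\,\delta_1.$$
We derive the contradiction $u(C)\le0$. If some $x_j>\alpha$, then $j\ne1$ and $A=\alpha H-(\alpha+1)E_j$. For $\alpha\ge1$ this has $u(A)\ge0$, and for $\alpha=0$ we get $u(C)\le\delta_j-\delta_1$.

Now let all $x_i\le\alpha$. If $\sum x_i\le3\alpha$, then $u(A)\ge\alpha\,u(l_0)\ge0$. Otherwise either $A^2\ge0$, and $u(A)\ge0$ by the light cone lemma, or $A^2=-1$, $K\cdot A=1$ and $\alpha\ge1$. We show by induction on $\alpha$ that every class with these last three properties has nonnegative area. If some $x_i<0$, deleting that term gives a class of nonnegative square and smaller area. If not, $3\alpha+1=\sum x_i\le\sum x_i^2=\alpha^2+1$ gives $\alpha\ge3$. After sorting, either $A$ is reduced, or reflection in $l_0$ replaces $\alpha$ by a smaller number which is at least $2\alpha-\sqrt{3\alpha^2+3}>0$.
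\end{proof}

\subsection{Curves of nonpositive area}
Say that a tamed $J$ is \emph{ruled} by $F$ if $F$ is represented by an embedded $J$-sphere. By Lemma \ref{nef} and \cite{LZ2,Z2}, this holds on $\A_u$. By the same references, the $J$-cycles in the class $F$ are then the fibres of a continuous map $X\to S^2$. Finitely many fibres are reducible, and each of these is a tree of transverse embedded spheres obtained from a smooth fibre by blow-ups.

A curve $C$ is \emph{vertical} if $C\cdot F=0$. Otherwise it is \emph{horizontal}, and is a branched cover of $S^2$ of degree $C\cdot F$. Curves of degree one and two are \emph{sections} and \emph{bisections}. Sections are embedded spheres.

Let $D=\sum C_i$ be a sum of distinct horizontal curves, of total degree $d$. With $p_a$ the arithmetic genus, put
$$q=\chi(K+D+F)=\sum p_a(C_i)+\sum_{i<j}C_i\cdot C_j+\sum(C_i\cdot F-1).$$
If $q=0$, then $D$ consists of disjoint sections. If $q=1$, then either $D$ consists of sections with a single transverse intersection, or it is a disjoint union of sections and one embedded rational bisection.

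The vertical exceptional classes are $E_i$ and $F-E_i$ for $i\ge2$, so $0\le D\cdot E_i\le d$. Call the index $i$ \emph{essential} if $2\le D\cdot E_i\le d-2$, and let $N$ be the number of essential indices. Blowing up a point of multiplicity at most one on $D$ does not change $N$.

\begin{proposition}\label{list}
Assume \eqref{hyp}. Let $J$ be ruled by $F$, and suppose that every $C_i$ has nonpositive area. Then $q\le1$ and $d\le5$. If $d=4$, then either $q=0$ and $N\le9$, or $q=1$ and $N=5$. If $d=5$, then $q=0$ and $N=6$.
\end{proposition}
\begin{proof}
If $d=1$ then $q=0$. If $d\ge2$ then $q\le1$ by Lemma \ref{moving}, since $u(K+D+F)\le f-s$.

Let $e=d-2\ge2$ and start with $M=K+D+2F$. Subtract from $M$ each vertical exceptional class $E$ with $M\cdot E=-1$; this does not change $\chi$. Now $0\le M\cdot E_i\le e$ for $i\ge2$, and the essential indices are those where both inequalities are strict. The reflections in $l_0,l_2,\dots,l_{n-1}$ generate a finite group fixing $F$. It permutes the numbers $m=M\cdot E_i$ and replaces some of them by $e-m$. Use it to make $M$ nonnegative on these roots. We obtain
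$$M=M_0+jF,\qquad M\cdot F=e,\qquad \chi(M)=e+1+q,\qquad u(M)+s\le2f,$$
where $j\in\mathbb Z$ and $M_0$ is a nonnegative integral combination of $H,F',T_3,\dots,T_n$. Here $H$ and $F'$ have degree one, the $T_k$ have degree two, and $\chi(M)=\chi(M_0)+(e+1)j$.

\emph{The case $d=4$.} For $M_0=2H,\ H+F',\ 2F'$ we have $\chi(M_0)=6,5,3$. The middle class is impossible modulo $3$, and the others give $q=N=0$. For $M_0=T_k$ we have $N=k-1$ and $\chi(M_0)=10-k$, so $N+q=6+3j$. The area bound gives $j\le1$. If $q=1$, then $M$ is $T_3-F$, $T_6$ or $T_9+F$. The first is excluded by \eqref{areas} and the last by \eqref{hyp2}.

\emph{The case $d=5$.} The area bound gives $j\le0$, and $\chi(M)\in\{4,5\}$ leaves the following classes.
$$\begin{array}{l|l|l}
M_0&\chi(M_0)&M\\\hline
3H,\ 2H+F',\ H+2F',\ 3F'&10,\ 9,\ 7,\ 4&2H+F'-F,\quad 3F'\\
F'+T_k&13-k&M_0\ (k=8,9),\quad M_0-F\ (k=4,5)\\
H+T_k&15-k&M_0\ (k=10,11),\quad M_0-F\ (k=6,7),\quad M_0-2F\ (k=3)
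\end{array}$$
In the last two rows, $M=M_0$ is excluded by \eqref{hyp2}. The class $H+T_6-F$ has area at least $2f$, because $\delta_2+\dots+\delta_6\le\nu+2\delta_1$. By \eqref{areas}, so do all other entries except $H+T_7-F$, for which $q=0$ and $N=6$.

\emph{The case $d\ge6$.} If $q=1$, some subsum has $d=5$ and $q=1$, which is impossible. So we may assume that $D$ consists of six disjoint sections. Let $N'$ indices have $D\cdot E_i=3$, and $N''$ have $D\cdot E_i\in\{2,4\}$. Each set of five sections has six essential indices, so $6N'+4N''=36$. The formula for $\chi(M)=5$ gives $3N'+N''\equiv0\pmod5$. Hence $(N',N'')=(4,3)$ and $M=T_5+T_8-F$. Then $u(M)+s>2f$ by \eqref{areas} and \eqref{hyp2}.
\end{proof}

\section{Homotopy type of symplectomorphism groups}\label{homotopy}

\subsection{Spaces of configurations}\label{spaces}
Let $Y$ be a rational 4-manifold with a tamed $J$. A \emph{configuration} is a finite union $Z$ of embedded $J$-spheres whose singularities are nodes, ordinary triple points, or tacnodes (simple tangencies of two branches). We label its components and singular points. Its \emph{type} $\tau$ records $Y$, the canonical class, the classes of the components, and the singular points with their incidences. Let $\A_\tau$ be the space of pairs $(J,Z)$ of type $\tau$. The quotient $\A_\tau\hq\Diff_h(Y)$ classifies smooth families of such objects with marked homology, which allows us to compare types on different manifolds.

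For an invariant space $\mathcal Y$ of almost complex structures or of pairs, put
$$R_*(\mathcal Y)=H_*(\mathcal Y\hq\Diff_h,\ \mathcal Y^{\rm int}\hq\Diff_h),$$
where $\mathcal Y^{\rm int}$ is the integrable part. We call $\tau$
\begin{itemize}
\item \emph{unobstructed} if $H^2(Y,T_Y(-\log Z))=0$ for all integrable $(J,Z)\in\A_\tau$;
\item \emph{good} if it is unobstructed and $R_*(\A_\tau)=0$;
\item \emph{very good} if moreover $R_*(\A_\tau)=0$ for all local coefficients on $\A_\tau\hq\Diff_h$.
\end{itemize}
The last vanishing says that the homotopy fibres of the inclusion are acyclic, so it passes to covering spaces. Vanishing of $R_*$ passes to quotients by finite groups of relabellings.

In the rest of this section $Z$ contains a complete fibre of a ruling, and its horizontal part has $q\le1$. Call $\tau$ \emph{saturated} if $Z$ contains all reducible fibres, and all fibres through a node of the horizontal part or a ramification point of a bisection. Adding these fibres to $Z$ creates only the allowed singularities, since a bisection has local intersection number at most two with a fibre. A bisection has exactly two ramification points; the fibres through them are the \emph{branch fibres}.

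We use three moves $\tau\mapsto\tilde\tau$.
\begin{itemize}
\item[(M1)] Blow up a singular point of $Z$ and take the total transform.
\item[(M2)] Do the same at a smooth point of a given component.
\item[(M3)] Add one more smooth fibre to a saturated configuration.
\end{itemize}
The following two lemmas are proved in Appendix \ref{diff}.

\begin{lemma}\label{moves}
On homotopy quotients, \emph{(M1)} induces a weak equivalence, and \emph{(M2)} and \emph{(M3)} induce bundles whose fibre is a sphere with labelled punctures. The integrable parts correspond. Unobstructedness is unaffected by the moves. It is also unaffected by deleting an exceptional sphere that passes through no triple point or tacnode, or a smooth fibre through a single node of the horizontal part.
\end{lemma}

The monodromy of these bundles is trivial on the homology of the fibre. So if $\tau$ is good, then $\tilde\tau$ is good. Also, $\tau$ is very good if and only if $\tilde\tau$ is.

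\begin{lemma}\label{strata}
In $\A_\sigma$, or in the space of all tamed structures, the locus where given spheres of negative square exist, with given tacnodes and triple points, is a co-oriented submanifold of finite codimension. It is transverse to the integrable structures if the resulting type is unobstructed. Fixing the saturation of $Z$ divides $\A_\sigma$ into finitely many such strata. They can be ordered so that each is closed in the complement of the preceding ones.
\end{lemma}

Let $\mathcal Z\subset\mathcal Y$ be such a submanifold, closed and of codimension $c$, and let both be transverse to the integrable structures. The two Thom isomorphisms then give an exact sequence
\begin{equation}\label{gysin}
\dots\to R_k(\mathcal Y\setminus\mathcal Z)\to R_k(\mathcal Y)\to R_{k-c}(\mathcal Z)\to\cdots,
\end{equation}
also with local coefficients defined on $\mathcal Y\hq\Diff_h$. So a type is good, or very good, if all its strata are. Conversely, if $R_*$ vanishes for $\mathcal Y$ and for all its strata but the open one, then it vanishes for that one too.

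\subsection{Cores}
Given a saturated type, apply (M1) until $Z$ has only nodes and its horizontal components are disjoint. Next, repeatedly blow down vertical $(-1)$-spheres that meet the rest of $Z$ in at most two points; this reverses (M1) or (M2). Finally delete the smooth fibres, keeping one if no other fibre is left. We call the result a \emph{core}. A type is good, or very good, if its core is.

A \emph{chain of length $m\ge1$} is a reduced fibre $R_0+\dots+R_m$ with self-intersections $-1,-2,\dots,-2,-1$.

\begin{lemma}\label{fibres}
Let a core have horizontal degree $d\le5$, with $d\le4$ if there is a bisection $\Gamma$. Each reducible fibre other than a branch fibre is a chain whose ends each carry at least two horizontal points. A branch fibre is obtained from a chain $R_0+\dots+R_m$ by blowing up $R_0\cap R_1$, and $\Gamma$ meets the exceptional sphere $P$. If $m\ge2$, then two sections meet $R_m$.
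\end{lemma}
\begin{proof}
A $(-1)$-component of a fibre has at most two neighbours in it, and its multiplicity is the sum of theirs. A fibre with a multiple component has a multiple $(-1)$-component $P$, namely the last multiple component created. In a core $P$ must carry a horizontal point. So it has multiplicity two, meets $\Gamma$, and has two neighbours, both of multiplicity one. Contracting $P$ leaves no multiple $(-1)$-component, hence a reduced fibre. In a reduced fibre the $(-1)$-components are exactly the ends of the tree. Each end not adjacent to $P$ carries at least two horizontal points, and the lemma follows by counting these points.
\end{proof}

\begin{proposition}\label{low}
A type is very good if its horizontal part consists of at most three disjoint sections. A saturated type of horizontal degree at most three is very good.
\end{proposition}
\begin{proof}
First let $Z$ consist of a fibre and a section of square zero in $S^2\times S^2$. Gromov's two foliations \cite{Gro} identify $Y$ with the product of these two spheres, and $J$ with a structure preserving both factors of the tangent bundle. Such structures are tamed and form a contractible space. So the homotopy quotient is $B\Diff^+(S^2,\mathrm{pt})^2\simeq BT^2$. The integrable part is $B\mathrm{Aut}(\CP^1,\mathrm{pt})^2\simeq BT^2$, and $T_Y(-\log Z)=\mathcal O(1,0)\oplus\mathcal O(0,1)$. This type is very good.

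For the first assertion we may assume that the type is saturated, by Lemma \ref{strata}. By Lemma \ref{fibres} its core is an $S^2$-bundle with one fibre and $d\le3$ disjoint sections. If $d=3$, they all have square zero. If $d=1$ or $2$, we arrange this by blowing up a point of the fibre (a node if $d=2$), blowing down the old fibre, and repeating. The type then comes from the previous one by (M3) for the second ruling. If $d=0$, stratify by the section of least square. Either it is negative and unique, or it moves in a second ruling and we add one member. In both cases we are reduced to $d=1$. The strata exhaust the space through an increasing sequence of open finite unions, so \eqref{gysin} applies.

It remains to treat a core with a bisection $\Gamma$ and at most one section. Its only reducible fibres are two branch fibres $R_0+2P+R_1$. Contracting four spheres turns $\Gamma$ into a smooth rational bisection of an $S^2$-bundle, which has square $4$ by adjunction. Hence $\Gamma^2=0$, and $\Gamma$ is the fibre of another ruling. For this ruling the two spheres $P$ are disjoint sections and the rest of $Z$ is vertical. The first assertion applies.
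\end{proof}

\subsection{Configurations of degree four and five}
Here we modify a core so that one section $S$ becomes exceptional, and then delete it. Let $\sigma$ be the remaining type. For $J\in\A_\sigma$ the class $S$ is represented by $S'+V$, where $S'$ is a section and $V$ is a nonnegative combination of components of the reducible fibres. Intersecting $V=S-S'$ with the components of a chain gives the following rule.

\begin{quote}
$(\dagger)$ The coefficients of $V$ on a chain drop by one at each step from the component met by $S'$ to the component met by $S$, and are constant beyond these two components.
\end{quote}

\begin{proposition}\label{four}
A core with four sections and $N\le9$ is good.
\end{proposition}
\begin{proof}
Call the sections $S_1,S_2,S_3,S$. An \emph{$a$-chain} is a chain whose end $R_m$ meets $S$ and $S_a$; its end $R_0$ meets the other two sections. The square of the difference of two sections is minus the total length of the chains separating them. It follows that all four sections have the same square $-\kappa$, and that for each $a$ the $a$-chains have total length $\kappa$. Thus $N=3\kappa$ and $\kappa\le3$. If $\kappa=0$, we conclude by (M3) as above. Otherwise we argue by induction on $\kappa$, and then on the number of chains.

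The sphere $S_a$, together with the components $R_1,\dots,R_m$ of all $a$-chains, is a fibre of a second ruling. It meets $S$ with the lengths $m$ as multiplicities. By the Riemann--Hurwitz formula,
\begin{equation}\label{RH}
\sum_{\rm chains}(m-1)\le2\kappa-2
\end{equation}
if the type is nonempty. So we can choose $\kappa-1$ chains of length one with distinct values of $a$, unless $\kappa=3$ and the lengths are $(3),(3),(1,1,1)$. In that exceptional case choose two of the three short chains.

In each chosen chain blow down $R_1$. Then forget the resulting smooth fibre, which is determined by the node $S\cap S_a$. We get an equivalent type $\tau$ with $S^2=-1$ and $S\cdot S_a=\varepsilon_a$, where $\sum\varepsilon_a=\kappa-1$. Deleting $S$ gives a type $\sigma$ which is very good by Proposition \ref{low}. In particular $\tau$ is unobstructed.

Let $J\in\A_\sigma$, and write $S=S'+V$. Let $\{a,b,c\}=\{1,2,3\}$. If $S'=S_a$, then $(\dagger)$ on the $b$-chains gives $\varepsilon_c=V\cdot S_c\ge\kappa-\varepsilon_b$, which is false. Hence $V\cdot S_a\le\varepsilon_a$ for all $a$. On any chain where $V\ne0$, its coefficient on $R_0$ is positive, and $R_0$ meets two of the $S_a$. So $V\ne0$ forces $\kappa=3$ and, up to order, $\varepsilon=(1,1,0)$. Moreover $V=R_0+\dots+R_{m-1}$ on a single $3$-chain. In this case $S'$ is disjoint from the $S_a$, and the type $\sigma\cup S'$ has a core with $\kappa=2$.

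If $V=0$, then $S$ is embedded. In the exceptional case \eqref{RH} shows that $S$ meets $S_a$ transversally and away from the chains. So $\A_\tau$ is a double cover of $\A_\sigma$, and $\tau$ is very good. In all other cases $\varepsilon_a\le1$, and the configuration has type $\tau$ unless $S\cap S_a$ lies on an $a$-chain. Blowing up such a triple point lengthens that chain, so the core has the same $\kappa$ and fewer chains.

Thus $\A_\tau$ is the open stratum of $\A_\sigma$, and the other strata are good by induction. By \eqref{gysin}, $\tau$ is good.
\end{proof}

\begin{proposition}\label{five}
A core with five sections and $N=6$ is good.
\end{proposition}
\begin{proof}
Each of the six indices is essential for three of the five sets of four sections. By the start of the previous proof, the number of essential indices of such a set is divisible by $3$. These numbers add up to $18$, so one of them is $6$. Let $S_1,\dots,S_4$ be that set and $S$ the fifth section. Each end of each chain meets two of the $S_i$, and $S_i^2=-2$. Each index separates $S$ from two of the $S_i$, so $\sum(S-S_i)^2=-12$ and $S^2=-1$.

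Deleting $S$ gives a type $\sigma$ which is good by Proposition \ref{four}. For $J\in\A_\sigma$ write $S=S'+V$. Then $V\cdot S_i=0$ whenever $S_i\ne S'$, so $V$ vanishes on both ends of every chain. By $(\dagger)$, $V=0$. Hence the given type has the same space as $\sigma$.
\end{proof}

\begin{proposition}\label{bis}
A core with a bisection $\Gamma$, two sections $S_1,S_2$ and $N=5$ is good.
\end{proposition}
\begin{proof}
A chain is of the \emph{first kind} if both sections meet one end and $\Gamma$ meets the other end twice. Otherwise it is of the \emph{second kind}: $\Gamma$ meets both ends, $S_1$ meets $R_0$, and $S_2$ meets $R_m$. By Lemma \ref{fibres} a branch fibre has one of three forms:
\begin{itemize}
\item[(A)] $m=1$, and both sections meet $R_1$;
\item[(B)] $m\ge2$, and both sections meet $R_m$;
\item[(C)] $m=1$, $S_1$ meets $R_0$ and $S_2$ meets $R_1$.
\end{itemize}
Let $a$ be the total length of the chains of the first kind, plus $m-1$ for each fibre (B). Let $b$ be the total length of the chains of the second kind, plus the number of fibres (C). Then $a+b=N=5$.

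Contract each fibre onto a component of multiplicity one, choosing the one that meets both sections when there is one. The images $\bar S_1,\bar S_2$ are disjoint, $\bar\Gamma$ has arithmetic genus $a$, and $\bar\Gamma\cdot(\bar S_1+\bar S_2)=b$. The canonical class is $-\bar S_1-\bar S_2-2F$, so adjunction gives $b=2a+2$. Hence $a=1$ and $b=4$. Our choices distribute the four intersections arbitrarily between $\bar S_1$ and $\bar S_2$. With two on each we get $\bar S_i^2=0$, and so $S_i^2=-2$.

\emph{Step 1. If there is a fibre \emph{(B)} and the type is nonempty, then some chain of the second kind has length one.}
Otherwise the lengths are $(2,2)$ or $(4)$, or there is one chain of length $3$ and a fibre (C). In the first two cases we can contract so that $\bar\Gamma$ is tangent to both $\bar S_i$. In the last case first blow up the point where $S_1$ meets the fibre (C), and keep the new component; then $\bar\Gamma$ has contact of order three with $\bar S_2$. Contract the chain so that $\bar\Gamma$ has contact of order three with $\bar S_1$. In all cases the $\bar S_i$ are fibres of a second ruling, whose restriction to $\Gamma$ is totally ramified over both. It is also ramified at the cusp of $\bar\Gamma$ coming from (B). This contradicts the Riemann--Hurwitz formula for a map between spheres.

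\emph{Step 2. Suppose that no chain of the second kind has length one.}
There is no fibre (B), so there is a chain of the first kind, of length one. Blow down its end meeting the sections, and forget the fibre. Now $S=S_2$ is exceptional, and deleting it gives a very good type $\sigma$. For $J\in\A_\sigma$ write $S=S'+V$. Then $V\cdot\Gamma=0$. On the chains this gives $V=0$ by $(\dagger)$. On a branch fibre the coefficient of $P$ is the sum of those of $R_0$ and $R_1$, since $V\cdot P=0$, so $V=0$ there too. Thus $S$ is embedded. The point $S\cap S_1$ does not lie on a branch fibre, since blowing it up would give a fibre (B), contrary to Step 1. So the core is equivalent to a double cover of $\A_\sigma$, given by labelling the two points of $\Gamma$ on the forgotten fibre. It is very good.

\emph{Step 3. The general case, by induction on the number of chains.}
Take a chain of the second kind of length one, blow down its end $R_1$, and forget the fibre. We get an equivalent type $\tau$ in which $S=S_2$ satisfies $S^2=-1$, $S\cdot\Gamma=1$ and $S\cdot S_1=0$. Deleting $S$ gives a very good type $\sigma$, so $\tau$ is unobstructed.

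For $J\in\A_\sigma$ write $S=S'+V$; then $V\cdot\Gamma\le1$. On a fibre (C), as in $(\dagger)$, the coefficient of $V$ on $R_0$ exceeds that on $R_1$ by one if $S'$ meets $R_0$, and equals it otherwise. So $S'=S_1$ would give $V\cdot\Gamma\ge3$. Hence $V\cdot S_1=0$, and $V$ vanishes on every component meeting $S_1$. It follows that $V=0$ on the chains of the second kind and on the fibres (C). On any other fibre, $V\ne0$ exactly when $S'$ and $S$ meet different components. Solving for the coefficients, the contribution to $V\cdot\Gamma$ is then $2$ for a chain of the first kind, $2$ or $3$ for (B), and $1$ for (A). So $V\ne0$ only if $V=P+R_0$ on a single fibre (A). In $\sigma\cup S'$ that fibre has the form (C), and we obtain a core with $N=5$ and fewer chains.

If $V=0$, the configuration has type $\tau$ unless $S\cap\Gamma$ lies on a chain of the second kind. Blowing up that point again gives a core with $N=5$ and fewer chains. We conclude by \eqref{gysin}.
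\end{proof}

\subsection{Proof of the main theorem}
Assume \eqref{hyp}, and put $u_t=u+tF$. Let $\A_\infty$ be the set of tamed $J$ with canonical class $K$ that are ruled by $F$ and whose vertical curves have positive area. Such a $J$ has at most five curves of nonpositive area, by Proposition \ref{list}. So Lemma \ref{nef} and Proposition \ref{taming} give
$$\A_\infty=\bigcup_{t\ge0}\A_{u_t},\qquad \A_u=\{J\in\A_\infty:\text{ every curve has positive area}\}.$$

\emph{Step 1. Homology.}
Let $D$ be a set of horizontal classes of nonpositive area, possibly empty. Let $\A_D\subset\A_\infty$ be the set of $J$ for which each of them is represented by a curve. Stratify $\A_D$ by the saturation of $D$. By Proposition \ref{list}, every core that occurs is covered by one of Propositions \ref{low}, \ref{four}, \ref{five} and \ref{bis}. (For four sections of which two meet, blowing up their intersection changes $N$ from $5$ to $6$.) Hence $\A_D$ is a submanifold transverse to the integrable structures, and $R_*(\A_D)=0$.

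For $t\ge0$ such that $u_t\ge0$ on $D$, let $\U(D,t)\subset\A_D$ be the set where $u_t$ is positive on all other curves. This set is open in $\A_D$. Indeed, a point $J$ of it is tamed by a form in the class $u_{t+1}$, and so are nearby structures. Their curves with $u_t(C)\le0$ have degree at most two, hence bounded $u_{t+1}$-area. By Gromov compactness, the class of a curve $C\notin D$ of this kind occurring arbitrarily close to $J$ is a positive combination of classes in $D$, with $u_t(C)=0$. Positivity of intersections then gives $C^2\ge0$, contrary to the light cone lemma.

We show that $R_*(\U(D,t))=0$ by downward induction on the number of elements of $D$, which is at most five. The areas of all sections and bisections form a discrete subset of $\mathbb R$. So $\U(D,t)$ grows with $t$ at a discrete set of values, and for $t'$ slightly larger than $t$,
$$\U(D,t')=\U(D,t)\ \sqcup\ \bigsqcup_{D'}\U(D\cup D',t).$$
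Here $D'$ runs over finitely many nonempty sets of classes not in $D$ on which $u_t$ vanishes. A curve in $D'$ can degenerate only to curves of zero $u_t$-area, that is, only from a bisection to sections. By the argument just given, one of these sections is new. So if we order the strata by their number of sections, and then of curves, we can remove them one at a time as closed submanifolds. Induction and \eqref{gysin} give $R_*(\U(D,t))\cong R_*(\U(D,t'))$. The union of these increasing open sets is $\A_D$, so all these groups vanish. The case $\U(\emptyset,0)=\A_u$ is the homology isomorphism.

\emph{Step 2. Finiteness.}
Only finitely many classes of vertical curves, sections and bisections have area close to zero. So we can replace $u$ by a nearby rational reduced class with the same signs on all of them, without changing $\A_u$. By Matsusaka's theorem, one multiple of $u$ is very ample without higher cohomology on all the surfaces in $\I_u$. A polarized surface has finitely many markings taking its polarization to $u$. Hence the moduli stack is the quotient, by a projective linear group, of a finite cover of a subscheme of a Hilbert scheme. Its homology is therefore finitely generated in each degree. The stack is smooth since $H^2(T_X)=0$, and connected by Step 1.

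\emph{Step 3. Fundamental groups.}
Suppose that we do not have $\delta_2=\dots=\delta_5=f/2$. Then for some $k\in\{0,2,3,4\}$, either $u(l_k)>0$ or $k\ge n$. So $\omega$ is of type $\mathbb A$ in the sense of \cite{LLW}, where it is proved that $G_\omega$ is connected for every $c_1$-positive form of this type.

For $k=0,2,3,4$ let $Y$ be, respectively, $\CP^2$, $\CP^1\times\CP^1$, or the del Pezzo surface of degree $6$ or $5$. Consider the blow-ups of $Y$ at distinct ordered points, marked so that the simple roots other than $l_k$ lie in $H_2(Y)$ or are differences of exceptional curves of the blow-up. They are parametrized by a simply connected configuration space, and they are all ruled by $F$. By Proposition \ref{list}, a curve of nonpositive area on one of them is a vertical sphere, a section or a bisection. Its square is $-r\le-2$, and by Proposition \ref{low} it exists in complex codimension $r-1$.

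The case $r=2$ does not occur. The class of such a curve is a root \cite[Section 2.1]{LLW}. It is a positive root, because small blow-ups give a K\"ahler class that is positive on all simple roots. Having nonpositive area, it does not involve $l_k$. So it lies in $H_2(Y)$ or is a difference of exceptional curves, and neither is effective.

Hence $u$ is K\"ahler on a Zariski open subset $U$ of the configuration space whose complement has codimension at least two, and $\pi_1(U)=1$. The group of homologically trivial automorphisms of $Y$ is connected. The quotient of $U$ by it is thus a simply connected Zariski open substack of the smooth connected moduli stack. Therefore $\pi_1(\M_u)=1$, and Whitehead's theorem completes the proof of Theorem \ref{main}.\qed

\section{Applications}\label{appl}

\subsection{Toric manifolds}
Theorem \ref{toric} follows from Theorem \ref{main}, Serre's finiteness theorem and the next proposition.

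\begin{proposition}
If $\omega$ is toric, then \eqref{hyp} holds and $\delta_5<f/2$.
\end{proposition}
\begin{proof}
The number $s$ is the lattice perimeter of the moment polygon, so $s>0$. Normalize $f=1$. By Lemma \ref{nef} the invariant complex structure is ruled by $F$. The ruling is invariant and has two invariant fibres. A vertical exceptional class of least area is irreducible, since any representative has an exceptional component. Contracting such spheres successively, we see that the polygon comes from a trapezoid by cutting corners of sizes
$$\gamma=c_1=\min(\delta_2,1-\delta_2)\ \ge\ c_2=\delta_3\ \ge\ c_3=\delta_4\ \ge\cdots.$$
The trapezoid has two fibre edges of length $1$, and two section edges of total length $2\mu=1+2\delta_1-\delta_2+\gamma$. Thus
$$\gamma\le\tfrac12,\qquad \gamma\le\mu-\tfrac12,\qquad \nu\ge\mu+\tfrac12,\qquad u(T_{r+1})=2+2\mu-(c_1+\dots+c_r)\quad(r\ge2).$$
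Two cuts of size $\frac12$ in one fibre would leave an edge of length zero. Hence $\delta_5<\frac12$. Stop after $r\le n-1$ cuts, and put $\Sigma=c_1+\dots+c_r$. For \eqref{hyp2} it suffices to show that
\begin{equation}\label{goal}
\Sigma\le2\mu+1\ \text{ if }r\le8,\qquad \Sigma\le3\mu+\tfrac12\ \text{ if }r\le10.
\end{equation}
If some fibre has at most one cut, its edges have total length $1$. The perimeter is then at least $1$, and \eqref{goal} holds. So assume that each fibre has at least two cuts.

Consider one fibre, with $k$ cuts of total size $\sigma$. At each of its two corners use coordinates along the fibre edge and the section edge. An edge has a lattice length $\ell$ and a primitive direction $(p,q)$ with $p,q\ge1$, except for the remainder of the original edge, which has direction $(1,0)$. Summing over the edges of the fibre, put $y=\sum q\ell$ and $W=\sum(p+q-3)\ell$. Then
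$$\textstyle\sum p\ell=1,\qquad \sigma=\sum(p+q-1)\ell,\qquad 3\sigma=2+2y+W.$$
The first cut at a corner has size $\sum\min(p,q)\ell\le\gamma$, the sum now being over that corner. The two numbers $y$ add up to at most $2\mu$.

The direction $(p,q)$ needs $h$ cuts, where $h$ is the sum of the partial quotients of $q/p$. We have
\begin{equation}\label{cf}
p+q-3\le(h-2)\min(p,q).
\end{equation}
Indeed, let $q\ge p$. For $p=1$ we have $h=q$. For $p=2$, $p=3$ and $p\ge4$, the number $h-\lfloor q/p\rfloor$ is at least $2$, $3$ and $4$ respectively, and \eqref{cf} follows in each case. So a corner with $k'$ cuts contributes at most $\max(k'-2,0)\gamma$ to $W$, and $W\le(k-2)\gamma$.

We claim that $\sigma\le1+\gamma$ or $W\le(k-4)\gamma$. The second inequality holds if both corners have at least two cuts. Otherwise one corner has at most the edge $(1,1)$. Let the other have $k_-$ edges with $q<p$ and $k_+$ edges with $q>p$.
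\begin{itemize}
\item If $k_+\le1$, every edge has $q\le p$ or direction $(1,2)$. So $q-1\le\min(p,q)$, and $\sigma-1=\sum(q-1)\ell\le\gamma$.
\item If $k_+,k_-\ge2$, every edge has $h\le k-2$, and \eqref{cf} gives $W\le(k-4)\gamma$.
\item If $k_+\ge2$ and $k_-\le1$, an edge at a corner with $k'$ cuts satisfies $p+q-3\le-2p+k'\min(p,q)$. For $q\ge p$ this is \eqref{cf}, and for $(2,1)$ it holds since $k'\ge4$. The edge $(1,0)$ has $p+q-3=-2p$. Hence $W\le-2+k\gamma\le(k-4)\gamma$.
\end{itemize}
If both fibres have $\sigma\le1+\gamma$, then $\Sigma\le2+2\gamma\le2\mu+1$. Otherwise the two numbers $W$ add up to at most $(r-6)\gamma$, so $3\Sigma\le4+4\mu+(r-6)\gamma$. Since $\gamma\le\mu-\frac12$, this gives \eqref{goal}.
\end{proof}

\subsection{Equal blow-ups}
The next result extends the description in \cite{AKP} from total capacity less than $1$, where $U$ is the whole configuration space, to total capacity less than $3$.

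\begin{corollary}
Let $n\ge4$ and $u=H-\delta\sum E_i$, with $\delta\le2/9$ and $n\delta<3$. Let $U$ be the space of $n$-tuples of distinct points of $\CP^2$ such that
\begin{enumerate}
\item each line contains fewer than $1/\delta$ of the points;
\item each smooth conic contains fewer than $2/\delta$ of them;
\item if $(n+1)\delta\ge3$, no irreducible cubic contains all the points and is singular at one of them.
\end{enumerate}
Then $BG_\omega$ is weakly equivalent to $U\hq PGL_3(\mathbb C)$.
\end{corollary}
\begin{proof}
Both parts of Theorem \ref{main} apply. On a surface where $u$ is K\"ahler, each $E_i$ is a vertical exceptional class of least area for a ruling $H-E_j$, so it is irreducible. The surface is therefore a blow-up of $\CP^2$ at distinct points. On such a blow-up, apply Proposition \ref{list} to each ruling $H-E_i$. A curve $aH-\sum m_iE_i$ of nonpositive area is a smooth sphere with $m_i\ge a-2$ for all $i$. Adjunction gives $a\le3$, and the three conditions exclude $a=1,2,3$ in turn.
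\end{proof}

\section{Remaining cases}\label{rest}

We have not treated all forms with $c_1\cdot[\omega]>0$. For $n\le8$, condition \eqref{hyp} fails only for the monotone form on the del Pezzo surface of degree one. There $K+D+F$ can be the class of the anticanonical pencil, and Proposition \ref{list} fails. For larger $n$, the light cone lemma gives
$$A^2\le 2(A\cdot F)\,u(A)/f-(A\cdot F)^2u^2/f^2$$
for every class $A$. Applied to $T_9$ and $H+T_{11}$, it shows that \eqref{hyp} holds whenever $s>0$ and $u^2\ge f^2$. So the positive forms we miss have small volume compared with their fibre.

When $\delta_2=\dots=\delta_5=f/2$ we obtain only a homology isomorphism, because removing strata by \eqref{gysin} does not control all local coefficients. We expect $\M_u\to BG_\omega$ to be a weak equivalence for every $c_1$-positive form, but we do not prove this.

\appendix
\section{A numerical criterion for taming}\label{NM}

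Zhang \cite{Z1} proved a criterion of the following kind for $n\le9$. We give an argument for all $n$. It rests on positivity of intersections with Sullivan's complex cycles, an approach developed in \cite{Cat}.

\begin{proposition}\label{taming}
Let $J$ be a tamed almost complex structure on $X$. If $v^2>0$ and $v$ is positive on every curve, then $v$ contains a form taming $J$.
\end{proposition}
\begin{proof}
A complex cycle is a closed current $T=\xi\,\mu$, where $\mu$ is a finite positive measure and $\xi$ is a field of unit complex bivectors. By Sullivan's duality \cite{Sul}, it suffices to show that $v\cdot T>0$ whenever $T\ne0$. The monotonicity formula \cite{PR} gives $\mu(B_r)=O(r^2)$ uniformly for balls of radius $r$.

Let $\phi:\Sigma\to X$ parametrize a curve $C$. Choose finitely many sections spanning $\phi^*TX$, and let $\phi_w$ be the exponential of their linear combination with coefficients $w$. Average the currents $\phi_w(\Sigma)$ against a bump function at scale $|w|\le\epsilon$. The result is a smooth closed form dual to $C$. For each $z\in\Sigma$, the distribution of $\phi_w(z)$ has density $O(\epsilon^{-4})$ and is supported in a ball of radius $c\epsilon$.

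In a holomorphic coordinate $z=x+iy$ we have $\partial_y\phi_w=J\partial_x\phi_w+O(\epsilon)$. If $a$ is the component of $\partial_x\phi_w$ orthogonal to $\xi$, then $\xi\wedge\partial_x\phi_w\wedge\partial_y\phi_w\ge\frac12|a|^2-O(\epsilon^2)$. Evaluating $T$ on the averaged form gives
\begin{equation}\label{est}
T\cdot C\ \ge\ I_\epsilon-c'\epsilon^{-2}\int_\Sigma\mu\bigl(B_{c\epsilon}(\phi(z))\bigr)\,dz,
\end{equation}
where $I_\epsilon\ge0$ is the integral of $\frac12|a|^2$ against these densities, $\mu$ and $dz$.

The last term in \eqref{est} is bounded, by monotonicity. If $\mu(C)=0$, it tends to zero. Indeed, small discs around the critical points of $\phi$ contribute at most a constant times their area. By Fubini's theorem, the rest is at most a constant times the mass of the $c\epsilon$-neighbourhood of $C$. So $T\cdot C\ge0$ if $\mu(C)=0$.

In general \eqref{est} bounds $I_\epsilon$. Let $r$ be the distance to $C$. Near a smooth point of $C$, this bound gives $\int_{0<r<\epsilon}\bigl|dr|_\xi\bigr|^2d\mu=O(\epsilon^2)$. For a cutoff function $\beta(r/\epsilon)$, the Cauchy--Schwarz inequality then shows that $T\wedge d\beta$ has mass $O(\mu(0<r<\epsilon)^{1/2})$, which tends to zero. So the restriction of $T$ to $C$ is closed along the smooth part of $C$. Points have no mass, and by the constancy theorem this restriction is a nonnegative multiple of $C$.

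Only countably many curves have positive mass. Hence $T=\sum t_iC_i+T'$, where $t_i>0$ and $T'$ is a complex cycle with no mass on any curve. Then $T'$ is nonnegative on all curves, and so on all rational classes in the forward cone. Thus $[T']$ lies in the closed forward cone. If $T'\ne0$, its class is nonzero because $J$ is tamed, and $v\cdot T'>0$. Therefore $v\cdot T>0$.
\end{proof}

\section{Differential topology of the strata}\label{diff}

As in \cite{AGK}, transversality arguments are carried out in Banach completions, which does not change weak homotopy types.

\begin{proof}[Proof of Lemma \ref{moves}]
In (M2) we first mark a smooth point $p$ on the given component. This is a bundle with the stated fibre. In (M3) the new fibre is parametrized by its image in the base, or by one of its two labelled points on the bisection. It remains to show that blowing up a singular or marked point $p$ is an equivalence.

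Fix the complex model for the germ of $Z$ at $p$, namely $y=0$, $xy=0$, $xy(x+y)=0$ or $y(y-x^2)=0$, and fix its blow-up along the exceptional sphere $E$. Let $L$ be the compact group of unitary symmetries of the model preserving each branch. Complex blow-up identifies two kinds of objects: pairs $(J,Z)$ with a holomorphic identification with the model near $p$, and pairs with such an identification near $E$. Tameness is preserved in both directions \cite{MP}. We claim that, modulo $L$, forgetting the identification is a weak equivalence on both sides. For integrable structures this holds because the automorphism group of the model germ retracts to $L$.

In general, choose a chart at $p$, or a tubular neighbourhood of $E$, which is complex linear along this centre and takes the model branches to those of $Z$. The space of choices is weakly equivalent to $L$. Now $J$ and the model structure agree along the centre, and both preserve the tangent planes of the branches. These conditions are convex in the Cayley chart at the model structure. Interpolating with a cutoff in a thin neighbourhood makes $J$ equal to the model near the centre. For a compact family the change is $C^0$-small, so tameness is preserved. Structures already equal to the model near the centre remain so.

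A tacnode needs one preliminary step for the chart to exist. Choose coordinates in which one branch is $y=0$, $J$ is standard along it, and the other branch is $y=x^2+O(|x|^3)$. Under the rescalings $(x,y)\mapsto(tx,t^2y)$, both $J$ and the branches converge smoothly to the model as $t\to0$. Apply this deformation in a small ball, and cut it off on an annulus where the branches are disjoint. There, adjust $J$ so that it preserves their tangent planes. This is again a $C^0$-small change.

By Serre duality, $H^2(T_Y(-\log Z))$ is dual to the space of logarithmic $1$-forms with values in the canonical bundle. In each of the four models, the local generators of this sheaf lift to the blow-up. (For the last two, the logarithmic forms are generated by $dg/g$ and by $(x\,dy-y\,dx)/g$ or $(x\,dy-2y\,dx)/g$, where $g$ is the equation.) So blowing up does not change $H^2$. Finally, deleting a component $C$ enlarges $T_Y(-\log Z)$ by a quotient which is a line bundle on $C$. In the stated cases, and in (M3), its degree is at least $-1$, so $H^2$ is unchanged.
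\end{proof}

\begin{proof}[Proof of Lemma \ref{strata}]
Universal moduli spaces of simple spheres with conditions on values and $1$-jets are manifolds, and they project to the space of almost complex structures by Fredholm maps \cite{MS,CM}. The added spheres have negative square, so each is unique and its normal Cauchy--Riemann operator is injective. Hence forgetting them is an injective immersion of finite codimension, and an embedding by Gromov compactness. The normal bundle is the cokernel of a Cauchy--Riemann operator with complex linear constraints, so it is canonically oriented.

Since $H^2(T_Y)=0$, the integrable structures form a submanifold, whose tangent space maps onto $H^1(T_Y)$ \cite[Section 2]{AGK}. Put $Q=T_Y/T_Y(-\log Z)$. This is the sheaf of normal fields to the components satisfying the linearized condition at each tacnode and triple point. At an integrable $J$, the cokernel of the projection from $\A_\tau$ is therefore $H^1(Q)$. The exact sequence
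$$H^1(T_Y)\to H^1(Q)\to H^2(T_Y(-\log Z))$$
shows that the projection is transverse to the integrable structures when $\tau$ is unobstructed. A subconfiguration of an unobstructed configuration is unobstructed, so the same holds for $\sigma$ at these points. This gives transversality inside $\A_\sigma$.

There are finitely many classes of vertical curves, hence finitely many saturations. In a limit, the monoid of effective vertical classes can only grow, and it determines the vertical curves. When it is constant, tacnodes and triple points persist in the limit. This gives the ordering.
\end{proof}

\end{document}
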